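\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks,citecolor=blue,linktocpage]{hyperref}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\tX}{{\widetilde X}}
\newcommand{\tY}{{\widetilde Y}}
\newcommand{\T}{\Theta}
\newcommand{\eq}{\coloneqq}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hess}{Hess}
\newlist{anumerate}{enumerate}{1}
\setlist[anumerate]{label=(\alph*)}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
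\newtheorem{theoremi}{Theorem}
\newtheorem{corollaryi}[theoremi]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Quartic threefolds and abelian sixfolds]{Quartic threefolds uniformizing the moduli space of abelian sixfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a general principally polarized abelian sixfold is the intermediate Jacobian of a quartic threefold with $24$ nodes, in finitely many ways, and of a one-parameter family of sextic double solids with $46$ nodes. It follows that the Severi varieties of quartic threefolds with $24$ nodes and of sextic surfaces with $46$ nodes have components which are not unirational. The proof is a degeneration to the Burkhardt quartic.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $(A, \T)$ be a general principally polarized abelian variety (ppav) of dimension $g$.
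To construct interesting subvarieties of $A$ or of $\T$, one usually begins by attaching $A$ to a simpler variety.
For $g \le 3$ it is a Jacobian, and for $g \le 5$ it is a Prym variety.
Prym structures are the basis of the proofs of the general Hodge conjecture for the primal cohomology of $\T$ when $g = 4$ \cite{IvS} and $g = 5$ \cite{ITW}.
The $27$ surfaces of Conder, Dewey and Izadi \cite{CDI} come from the $27$ Prym structures on an abelian fivefold \cite{DS}.
In dimension $4$ there is also a description by Fano threefolds, due to Clemens \cite{Clemens}: $A$ is the intermediate Jacobian of a quartic double solid with six nodes.

For $g = 6$, Prym varieties fill a locus of codimension $3$ in the moduli space $\cA_6$.
Moreover $\cA_6$ has nonnegative Kodaira dimension \cite{DSS} (it is shown to be zero in \cite{Wang}), so no unirational family can dominate it.
The only uniformization of $\cA_6$ that we know of in the literature is the one proposed by Kanev and established by Alexeev, Donagi, Farkas, Izadi and Ortega \cite{ADFIO}.
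It presents $A$ as a Prym--Tyurin variety of a curve of genus $46$, which covers $\bP^1$ with degree $27$ and monodromy group $W(\mathsf E_6)$.

In this paper we uniformize $\cA_6$ by hypersurfaces.
Let $X \subset \bP^4$ be a quartic whose singularities are $\delta$ nodes imposing independent conditions on cubics.
The blow-up of $X$ at its nodes has an intermediate Jacobian $J(X)$, which is a ppav of dimension $30 - \delta$.
These quartics form a locally closed subvariety $\cV_\delta \subset \bP^{69}$ of codimension $\delta$, so one expects them to depend on $45 - \delta$ moduli.
When $\delta = 24$,
\[
	\dim J(X) = 6 \qquad \text{and} \qquad 45 - \delta = 21 = \dim \cA_6.
\]
Similarly, let $\cW_\delta \subset \bP^{83}$ parameterize the double covers $Y \to \bP^3$ branched along a sextic whose singularities are $\delta$ nodes imposing independent conditions on quintics.
Here $J(Y)$ has dimension $52 - \delta$.
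We prove:

\begin{theoremi}\label{thmmain}
Let $(A, \T)$ be a general ppav of dimension $6$.
\begin{anumerate}
\item
	There is a quartic threefold $X \in \cV_{24}$ with $J(X) \cong (A, \T)$.
	Up to projective equivalence there are only finitely many.
\item
	There is a sextic double solid $Y \in \cW_{46}$ with $J(Y) \cong (A, \T)$.
	Up to projective equivalence these form a family of dimension one.
\item
	For every $g$ with $1 \le g \le 30$, there is a component of $\cV_{30 - g}$ whose image in $\cA_g$ has dimension
	\[
		\min\left(g + 15, \ \frac{g (g + 1)}{2}\right).
	\]
\end{anumerate}
\end{theoremi}

Part (c) says that, on these components, the period map is dominant for $g \le 6$ and generically finite modulo $\PGL_5$ for $g \ge 6$.

Prym varieties are related to conic bundles \cite{Beauville}, and $W(\mathsf E_6)$-covers to fibrations in cubic surfaces.
The threefolds of Theorem~\ref{thmmain} are of a different kind.
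They are $\bQ$-factorial, so by \cite{Mella} and \cite{CheltsovPark} they are not birational to any conic bundle or del Pezzo fibration.

The theorem also lets us transfer known facts about abelian sixfolds to nodal hypersurfaces.

\begin{corollaryi}\label{cormain}
Let $\cV \subseteq \cV_{24}$ and $\cW \subseteq \cW_{46}$ be components which dominate $\cA_6$.
\begin{anumerate}
\item
	Neither $\cV$ nor $\cW$ is unirational, and $\cV / \PGL_5$ has nonnegative Kodaira dimension.
\item
	A general abelian sixfold is the intermediate Jacobian of uncountably many pairwise non-birational sextic double solids.
\item
	If $X$ is a very general member of $\cV$ or $\cW$, then $X$ is not stably rational, and the degree of any dominant rational map $\bP^3 \dashrightarrow X$ is divisible by $6$.
\end{anumerate}
\end{corollaryi}

Our motivation was the general Hodge conjecture for the primal cohomology in dimension $6$ (see \cite{IzadiWang}).
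We do not prove that conjecture here.

To prove Theorem~\ref{thmmain} we start from the Burkhardt quartic, whose $45$ nodes can be smoothed independently.
We keep $24$ of them and smooth the other $21$.
Each smoothed node contributes the square of its vanishing cycle to the logarithmic derivative of the period matrix.
Hence the period map is dominant if these $21$ squares are linearly independent.
Residues of cubic forms turn this into a statement about $21$ explicit vectors in $\bZ^6$, which we check by hand.
The double solids are then obtained by projecting from a node and smoothing one of the new nodes that appear.

The strategy of proving dominance by finding $21$ independent monodromy forms at a totally degenerate point is that of \cite{ADFIO}.
For cubic threefolds, the Segre cubic has been used as such a point by Gwena \cite{Gwena} and by Engel, de Gaay Fortman and Schreieder \cite{EGFS1}.
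The link between vanishing cycles and forms passing through the nodes goes back to Clemens \cite{Clemens} and Werner \cite{Werner}.

Section~\ref{secNodal} recalls what we need about nodal threefolds and their parameter spaces.
Section~\ref{secDeg} studies the period map near a nodal fiber.
In Section~\ref{secBurkhardt} we describe the Burkhardt quartic and select the $24$ nodes, and in Section~\ref{secFamilies} we study its partial smoothings.
Section~\ref{secProjection} passes from quartics to double solids.
The theorem and its corollary are proved in Section~\ref{secProof}, and the computation with the $21$ vectors is in the Appendix, Section~\ref{secApp}.

\section*{Notation}

We work over $\bC$.
A \emph{node} is an ordinary double point, and a variety is \emph{nodal} if all of its singular points are nodes.
The blow-up of a nodal threefold $X$ at all of its nodes is denoted by $\tX$.
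Its exceptional divisors are smooth quadric surfaces.
For a quartic form $F$ in $x_0, \dots, x_4$ we write $X_F \subset \bP^4$ for its zero locus.

A finite subset of $\bP^n$ is \emph{independent in degree $e$} if it imposes independent conditions on forms of degree $e$.
It is then independent in all higher degrees.

We set $\omega \eq e^{2 \pi i / 3}$ and $\sqrt{-3} \eq \omega - \omega^{-1}$.
The unit sphere in $\bR^4 \subset \bC^4$ is denoted by $S^3$.

\section{Nodal threefolds and intermediate Jacobians}\label{secNodal}

\subsection{The defect}\label{defect}
Let $X$ be a nodal quartic threefold or a nodal sextic double solid, with $\delta$ nodes.
Nodes are rational singularities, so $H^i(\tX, \cO_\tX) = H^i(X, \cO_X) = 0$ for $i > 0$.
The intermediate Jacobian $J(X) \eq J(\tX)$ is therefore a ppav \cite{ClemensGriffiths}.

The \emph{defect} $d$ of a quartic is $\delta$ minus the number of conditions which its nodes impose on cubics.
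The defect of a double solid is $\delta$ minus the number of conditions which the nodes of its branch surface impose on quintics.
By \cite{Clemens, Werner, Cynk},
\begin{equation}\label{betti}
	b_2(\tX) = 1 + \delta + d, \qquad b_3(\tX) = 2 (h - \delta + d),
\end{equation}
where $h = 30$ for quartics and $h = 52$ for sextic double solids.
In particular, if $d = 0$ then the class group of $X$ has rank one and $X$ is $\bQ$-factorial.

\subsection{Critical values}\label{critical}
Let $F_0$ be a form of degree $e$ defining a nodal hypersurface in $\bP^n$, and let $N$ be its set of nodes.
Near each $p \in N$ we view forms as functions on a fixed affine chart.
By the Morse lemma with parameters, for $F$ close to $F_0$ there are local coordinates near $p$, depending holomorphically on $F$, in which
\begin{equation}\label{morse}
	F = y_1^2 + \dots + y_n^2 - t_p(F).
\end{equation}
Let $p(F)$ be the critical point $y = 0$.
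The derivatives of $t_p(F)$ and $p(F)$ at $F_0$, in the direction of a form $G$, are
\begin{equation}\label{derivatives}
	\dot t_p = -G(p), \qquad \dot p = -\Hess_p(F_0)^{-1} \, dG(p).
\end{equation}
If $N$ is independent in degree $e$, it follows that the $t_p$ are some of the coordinates on a small polydisc $\Delta$, centered at $F_0$, in the space of forms.
For $F \in \Delta$, the singular points of $\{F = 0\}$ are the points $p(F)$ with $t_p(F) = 0$, and they are nodes.

\subsection{Severi varieties}\label{severi}
The sets $\cV_\delta$ and $\cW_\delta$ consist of the threefolds with $\delta$ nodes and defect zero.
By \S\ref{critical} they are smooth and locally closed, of pure dimensions $69 - \delta$ and $83 - \delta$.
Blowing up the nodes gives smooth projective families over their affine cones.
We obtain period maps
\[
	J : \cV_\delta \to \cA_{30 - \delta}, \qquad J : \cW_\delta \to \cA_{52 - \delta}.
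\]
They are algebraic \cite{Borel}, and constant on the orbits of $\PGL_5$ and $\PGL_4$ respectively.

\begin{lemma}\label{stabilizers}
	A nodal quartic threefold has finite stabilizer in $\PGL_5$ if some $22$ of its nodes are independent in degree $3$.
	A nodal sextic surface has finite stabilizer in $\PGL_4$ if some $23$ of its nodes are independent in degree $5$.
\end{lemma}
\begin{proof}
	It is enough to show that only the identity fixes every node.
	The fixed points of a nontrivial element of $\PGL_{n + 1}$ lie in $\bP(E) \cup \bP(E')$, where $E$ is one eigenspace and $E'$ is the sum of the others.
	Both subspaces are proper and $\dim E + \dim E' \le n + 1$.
	For $n = 4$ such a union imposes at most $20 + 1$ conditions on cubics.
	For $n = 3$ it imposes at most $21 + 1$ conditions on quintics.
\end{proof}

\section{Nodal degenerations}\label{secDeg}

\begin{definition}
	A \emph{nodal degeneration} is a flat projective family of threefolds $\cY \to \Delta$ over a small polydisc, with the following properties.
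	The central fiber $Y_0$ is nodal, with set of nodes $N$.
	Near each $p \in N$ the family has equation $y_1^2 + \dots + y_4^2 = t_p$, where the $t_p$ are distinct coordinates on $\Delta$.
	The smooth fibers satisfy $h^{1, 0} = h^{3, 0} = 0$.
\end{definition}

We let $\Delta^* \subset \Delta$ be the open set where no $t_p$ vanishes, and we shrink $\Delta$ whenever it is convenient.

\subsection{Vanishing cycles}\label{vanishing}
We recall some Picard--Lefschetz theory (see \cite[Chapters 2 and 3]{VoisinBook}).
When $t_p \ne 0$, the fiber $Y_t$ contains the vanishing sphere $\nu_p \eq \sqrt{t_p} \, S^3$.
Its orientation does not depend on the square root, because $-1$ preserves the orientation of $S^3$.
The classes of the $\nu_p$ are pairwise orthogonal flat sections of $H_3(Y_t, \bZ)$ over $\Delta^*$.
The monodromy around $t_p = 0$ is $x \mapsto x \pm \langle x, \nu_p \rangle \nu_p$.

Let $t \in \Delta$, put $S \eq \{p \mid t_p = 0\}$, and let $t' \in \Delta^*$ be close to $t$.
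Up to homotopy, $Y_t$ is obtained from $Y_{t'}$ by attaching a $4$-cell along $\nu_p$ for each $p \in S$.
Hence there is an exact sequence
\begin{equation}\label{specialization}
	\bigoplus_{p \in S} \bZ \nu_p \longrightarrow H_3(Y_{t'}, \bZ) \longrightarrow H_3(Y_t, \bZ) \longrightarrow 0,
\end{equation}
whose second map sends $\nu_p$ to $\nu_p$ for $p \notin S$.

\subsection{The period map}
The next statement is a standard consequence of the nilpotent orbit theorem.
We include a direct proof.

\begin{proposition}\label{rank}
	In a nodal degeneration, the generic rank of the period map $t \mapsto J(Y_t)$ is at least the dimension of the span of the squares $\nu_p^2$ in $\Sym^2 H_3(Y_t, \bC)$.
\end{proposition}
\begin{proof}
	The $\nu_p$ span an isotropic sublattice of the unimodular lattice $H_3(Y_t, \bZ) / \text{torsion}$.
	So we can choose a symplectic basis $\alpha_1, \dots, \alpha_g, \beta_1, \dots, \beta_g$ for the polarization such that $\nu_p = \sum_i n_{p i} \alpha_i$, with $n_p \in \bZ^g$.
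	The $\alpha_i$ are invariant under monodromy.
	Let $\eta_1, \dots, \eta_g$ be the basis of $H^{2, 1}(Y_t)$ dual to them, and put $\tau_{i j} \eq \int_{\beta_j} \eta_i$.
	Then $\tau$ is a multivalued holomorphic map from $\Delta^*$ to the Siegel upper half-space.
	Going around $t_p = 0$ adds $\pm n_p n_p^{\mathsf T}$ to it.

	Fix $m \in \bZ^g$.
	The function $\exp(2 \pi i \, m^{\mathsf T} \tau m)$ on $\Delta^*$ is single-valued, bounded and nowhere zero.
	It therefore extends to $\Delta$, where it is a unit times a monomial $\prod_p t_p^{k_p}$.
	The exponent $k_p$ is its winding number around $t_p = 0$, namely $\pm (m \cdot n_p)^2$.
	Taking logarithmic derivatives and letting $m$ vary, we find
	\[
		\lim_{t \to 0} \ 2 \pi i \, t_p \frac{\partial \tau}{\partial t_p} = \pm n_p n_p^{\mathsf T}.
	\]
	The right-hand side is the matrix of $\pm \nu_p^2$.
	Linear independence is an open condition, so the rank of $d\tau$ satisfies the stated bound for all $t \in \Delta^*$ close to $0$.
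\end{proof}

\begin{lemma}\label{onenode}
	Let $\cY \to \Delta$ be a nodal degeneration over a disc, with a single node.
	If $b_3(\tY_0) = b_3(Y_t)$ for $t \ne 0$, then $J(Y_t)$ tends to $J(\tY_0)$ in $\cA_g$ as $t \to 0$.
\end{lemma}
\begin{proof}
	Consider the specialization and pull-back maps
	\[
		H^3(Y_t, \bZ) \longleftarrow H^3(Y_0, \bZ) \longrightarrow H^3(\tY_0, \bZ).
	\]
	By \S\ref{vanishing}, the first is injective and its image is the annihilator of the vanishing cycle $\nu$.
	The second is surjective, since the exceptional quadric has no cohomology in degree $3$.
	The hypothesis forces all three groups to have the same rank.
	Thus $\nu$ is torsion, and both maps are isomorphisms modulo torsion.
	They are induced by maps of degree one, so they identify the intersection forms.

	Since $\nu$ is torsion the monodromy is trivial, and the Hodge structures $H^3(Y_t)$ converge to the limit mixed Hodge structure $H^3_{\lim}$, which is pure.
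	The maps from $H^3(Y_0)$ to $H^3_{\lim}$ and to $H^3(\tY_0)$ are morphisms of mixed Hodge structures \cite[Chapters 5 and 11]{PetersSteenbrink}.
	Hence $H^3_{\lim} \cong H^3(\tY_0)$ as polarized integral Hodge structures, modulo torsion.
\end{proof}

\section{45 nodes}\label{secBurkhardt}

\subsection{The Burkhardt quartic}
The Burkhardt quartic $X_B$ (see \cite{JSV}) is defined by
\[
	B \eq x_0^4 - x_0 (x_1^3 + x_2^3 + x_3^3 + x_4^3) + 3 x_1 x_2 x_3 x_4.
\]
At a singular point with $x_0 = 1$, the vanishing of the partial derivatives gives $x_i^3 = x_1 x_2 x_3 x_4 = 1$ for all $i$.
At a singular point with $x_0 = 0$, two more coordinates vanish and the cubes of the remaining two have sum zero.
The singular set $N$ therefore consists of the following $45$ points.
\begin{itemize}
\item
	The $27$ points $p_a \eq (1, a_1, a_2, a_3, a_4)$, indexed by the group
	\[
		H \eq \{a \in \{1, \omega, \omega^2\}^4 \mid a_1 a_2 a_3 a_4 = 1\}.
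	\]
\item
	The $18$ points $q_{i j}^k$ with $x_i = \omega^k$, $x_j = -1$ and all other coordinates zero.
	Here $k \in \{0, 1, -1\}$ and $i j \in \{12, 23, 31, 14, 24, 34\}$.
\end{itemize}
The diagonal action of $H$ and the permutations of $x_1, \dots, x_4$ preserve $B$, and together they are transitive on each of the two kinds of points.
At $(1, 1, 1, 1, 1)$, in the chart $x_0 = 1$, the Hessian has eigenvalues $3, -9, -9, -9$.
At $(0, 1, -1, 0, 0)$, in the chart $x_1 = 1$, the quadratic part of $B$ is $-3 x_0 (x_2 + 1) - 3 x_3 x_4$.
So all $45$ points are nodes.

We use the coordinate vectors above to regard forms as functions on $N$.

\subsection{Cubics}
Consider the cubic
\[
	C \eq x_0^3 + x_0^2 \sum_i x_i + x_0 \sum_i x_i^2 + x_0 \sum_{i < j} x_i x_j + \sum_{i \ne j} x_i^2 x_j,
\]
where the indices run from $1$ to $4$.
It has $1 + 4 + 4 + 6 + 12 = 27$ terms.
Their exponents in $x_1, \dots, x_4$ are distinct in $(\bZ / 3)^4 / \langle (1, 1, 1, 1) \rangle$, which is the character group of $H$.
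Thus $a \mapsto C(p_a)$ is the sum of all characters of $H$.
For $a \in H$ put
\[
	C_a \eq C(x_0, x_1 / a_1, \dots, x_4 / a_4).
\]
By orthogonality of characters, and by direct substitution,
\begin{equation}\label{values}
	C_a(p_b) = \begin{cases} 27 & \text{if } a = b, \\ 0 & \text{otherwise,} \end{cases}
	\qquad\quad
	C_a(q_{i j}^k) = \omega^k \frac{a_j}{a_i} - \omega^{-k} \frac{a_i}{a_j}.
\end{equation}

\begin{lemma}\label{independence}
	The $27$ points $p_a$ are independent in degree $3$, and $N$ is independent in degree $4$.
\end{lemma}
\begin{proof}
	The first claim follows from \eqref{values}.
	The quartic $x_0 C_a$ vanishes at every node except $p_a$.
	The quartic $x_i x_j \prod_{l \ne k} (x_i + \omega^l x_j)$ vanishes at all of the $18$ nodes with $x_0 = 0$ except $q_{i j}^k$.
	Together these quartics span the functions on $N$.
\end{proof}

\subsection{24 nodes}\label{choice}
Consider the three elements
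\[
	a^{(1)} \eq (1, \omega^2, \omega^2, \omega^2), \quad
	a^{(2)} \eq (\omega^2, 1, \omega^2, \omega^2), \quad
	a^{(3)} \eq (\omega^2, \omega^2, 1, \omega^2)
\]
of $H$.
Let $S_0$ be the set of the $24$ nodes $p_a$ with $a \notin \{a^{(1)}, a^{(2)}, a^{(3)}\}$.
The six cubics
\begin{equation}\label{sixcubics}
	\frac{1}{\sqrt{-3}} \, C_{a^{(s)}} \quad (s = 1, 2, 3), \qquad x_s^3 - x_0^3 \quad (s = 1, 2, 3)
\end{equation}
vanish on $S_0$.
For a node $p$, let $v(p) \in \bC^6$ be the vector of their values at $p$.
We denote the corresponding basis of $\bC^6$ by $e_1, e_2, e_3, f_1, f_2, f_3$.

By \eqref{values}, $v(p_{a^{(s)}})$ is a nonzero multiple of $e_s$.
We have $a^{(s)}_i / a^{(s)}_j = \omega^{\delta_{s i} - \delta_{s j}}$, where $\delta_{s i}$ is the Kronecker symbol.
Hence the coefficient of $e_s$ in $v(q_{i j}^k)$ is the element of $\{0, 1, -1\}$ congruent to $k - \delta_{s i} + \delta_{s j}$ modulo $3$.
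If $(i, j, l)$ is a cyclic permutation of $(1, 2, 3)$, this gives
\begin{equation}\label{table}
	\renewcommand{\arraystretch}{1.3}
	\begin{array}{|c|c|c|}
		\hline
		k & v(q_{i j}^k) & v(q_{i 4}^k) \\
		\hline
		0 & f_i - f_j + e_j - e_i & f_i - e_i \\
		1 & f_i - f_j + e_l - e_j & f_i + e_j + e_l \\
		-1 & f_i - f_j + e_i - e_l & f_i + e_i - e_j - e_l \\
		\hline
	\end{array}
\end{equation}
Lemma~\ref{squares} in the Appendix shows that the squares of the $21$ vectors $v(p)$, $p \in N \setminus S_0$, form a basis of $\Sym^2 \bC^6$.

\begin{definition}
	For $S \subset N$, let $r(S)$ be the dimension of the space of functions on $N$ spanned by the products $c c'$, where $c$ and $c'$ are cubics vanishing on $S$.
\end{definition}

\begin{proposition}\label{subsets}
	For $1 \le g \le 30$ there is a set $S \subset N$ of $30 - g$ nodes, independent in degree $3$, such that $r(S) \ge \min\left(g + 15, \frac{1}{2} g (g + 1)\right)$.
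\end{proposition}
\begin{proof}
	By Lemma~\ref{squares}, the $21 \times 21$ matrix of the values on $N \setminus S_0$ of the pairwise products of the cubics \eqref{sixcubics} is invertible.
	These products therefore form a basis of the functions on $N$ which vanish on $S_0$.
	For $g = 6$ we can take $S = S_0$.

	For $g > 6$, remove any $g - 6$ points $p_a$ from $S_0$.
	The corresponding cubics $C_a$ vanish on the remaining set $S$, and their squares have linearly independent restrictions to $S_0$.
	Hence $r(S) \ge 21 + (g - 6) = g + 15$.

	For $g < 6$, add to $S_0$ any $6 - g$ nodes $p$ whose vectors $v(p)$ are linearly independent.
	The resulting set $S$ is independent in degree $3$.
	The linear combinations of the cubics \eqref{sixcubics} which vanish on $S$ form a space of dimension $g$.
	Its symmetric square injects into the functions on $N$, by the first paragraph.
\end{proof}

\section{Families of quartics}\label{secFamilies}

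By Lemma~\ref{independence} and \S\ref{critical}, the quartics $X_F$ form a nodal degeneration over a polydisc $\Delta$ centered at $B$, with $45$ vanishing cycles $\nu_p$.

\subsection{Relations between vanishing cycles}
We need one half of the classical description of these relations.

\begin{lemma}\label{relations}
	There are constants $\kappa_p \ne 0$ with the following property.
	If $\sum_{p \in N} n_p \nu_p = 0$ in $H_3(X_F, \bC)$ for some $F \in \Delta^*$, then
	\[
		\sum_{p \in N} n_p \kappa_p \, c(p) = 0 \quad \text{for every cubic } c.
	\]
\end{lemma}
\begin{proof}
	The $\nu_p$ are flat, so the relation holds for every $F \in \Delta^*$.
	Fix a small $\epsilon > 0$ and assume that $|t_p| < \epsilon^2$ for all $p$.
	In the coordinates \eqref{morse} near $p$, let
	\[
		\Gamma_p \eq \{\epsilon e^{i \phi} u \mid 0 \le \phi \le \pi, \ u \in S^3\}.
	\]
	This is a $4$-cycle in $\bP^4 \setminus X_F$, even when $t_p = 0$.
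	When $t_p \ne 0$, the real cone over $\Gamma_p$ with vertex $y = 0$ meets $X_F$ transversely along $\nu_p$.
	So $\Gamma_p$, suitably oriented, is the image of $\nu_p$ under the tube map $H_3(X_F) \to H_4(\bP^4 \setminus X_F)$.
	Writing $\Omega$ for a generator of $H^0(\bP^4, \Omega^4_{\bP^4}(5))$, we get
	\begin{equation}\label{integrals}
		\sum_{p \in N} n_p \int_{\Gamma_p} \frac{c \, \Omega}{F^2} = 0
	\end{equation}
	for $F \in \Delta^*$.
	Each integral is continuous on all of $\Delta$, so \eqref{integrals} also holds for $F = B$.

	For $F = B$ the integrand near $p$ is $h(y) \, dy_1 \wedge \dots \wedge dy_4 / (\sum y_i^2)^2$.
	Here $h$ is holomorphic, and $h(0)$ is $c(p)$ times a nonzero constant which does not depend on $c$.
	The cycle $\Gamma_p$ is invariant under $y \mapsto e^{i \phi} y$, so only the constant term of $h$ contributes to the integral.
	Finally,
	\[
		\int_{\Gamma_p} \frac{dy_1 \wedge \dots \wedge dy_4}{(\sum y_i^2)^2} = \pm \pi i \operatorname{vol}(S^3) \ne 0. \qedhere
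	\]
\end{proof}

\subsection{Partial smoothings}
We now keep some of the nodes.

\begin{proposition}\label{lowerbound}
	Let $S \subset N$ be a set of $\delta$ nodes which is independent in degree $3$.
	Then $\cV_\delta$ has a component which contains $X_B$ in its closure and whose image under $J$ has dimension at least $r(S)$.
\end{proposition}
\begin{proof}
	Put $T \eq N \setminus S$.
	Let $\Delta_S \subset \Delta$ be defined by $t_p = 0$ for $p \in S$, and let $\Delta_S^* \subset \Delta_S$ be the open set where $t_p \ne 0$ for $p \in T$.
	Independence is an open condition, so $\Delta_S^*$ is a connected open subset of the affine cone over $\cV_\delta$.
	We use the component that it determines.

	In the family of quartics over $\Delta_S$, blow up the sections $F \mapsto p(F)$ for $p \in S$.
	By \eqref{morse} the family is locally a product along these sections.
	The result is therefore a nodal degeneration over $\Delta_S$, with set of nodes $T$, whose fiber over $F \in \Delta_S^*$ is $\tX_F$.
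	Its vanishing cycles $\widetilde\nu_p$ are the preimages of the spheres $\nu_p \subset X_F$, for $p \in T$.

	Choose a basis $c_1, \dots, c_m$ of the cubics vanishing on $S$, and put $w(p) \eq (c_1(p), \dots, c_m(p))$.
	Suppose that
	\[
		\sum_{p \in T} n_p \widetilde\nu_p = 0 \quad \text{in } H_3(\tX_F, \bC).
	\]
	Push this relation forward to $X_F$.
	By \eqref{specialization}, it extends to a relation $\sum_{p \in N} n_p \nu_p = 0$ on a nearby smooth quartic.
	Since $w$ vanishes on $S$, Lemma~\ref{relations} gives $\sum_{p \in T} n_p \kappa_p w(p) = 0$.

	Hence $\widetilde\nu_p \mapsto \kappa_p w(p)$ defines a linear map from the span of the $\widetilde\nu_p$ to $\bC^m$.
	Passing to symmetric squares,
	\[
		\dim \langle \widetilde\nu_p^{\, 2} \mid p \in T \rangle \ \ge \ \dim \langle w(p)^2 \mid p \in T \rangle.
	\]
	The right-hand side is the rank of the matrix of the values of the products $c_i c_j$ on $T$, which is $r(S)$.
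	We conclude by Proposition~\ref{rank}.
\end{proof}

\section{Projection from a node}\label{secProjection}

In this section $\delta \ge 1$, and $X_F \in \cV_\delta$ has a node at $p \eq (1, 0, 0, 0, 0)$.
Write
\[
	F = x_0^2 F_2 + 2 x_0 F_3 + F_4,
\]
where $F_k$ is a form of degree $k$ in $x_1, \dots, x_4$.
The lines on $X_F$ through $p$ are parameterized by
\[
	Z \eq \{F_2 = F_3 = F_4 = 0\} \subset \bP^3.
\]

\begin{definition}
	We say that $F$ is \emph{transverse} if the scheme $Z$ consists of $24$ reduced points.
\end{definition}

\subsection{Lines through a node}
We first show that transversality can be achieved without losing any nodes.

\begin{lemma}\label{transverse}
	Every $F$ as above is a limit of transverse forms which define members of $\cV_\delta$ with a node at $p$.
\end{lemma}
\begin{proof}
	Let $\cU$ be a small neighborhood of $F$ in the set of forms which define members of $\cV_\delta$ with a node at $p$.
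	The position of a node is locally a submersion from $\cV_\delta$ to $\bP^4$, because $\PGL_5$ is transitive on $\bP^4$.
	So $\cU$ is a manifold.
	By \eqref{derivatives}, its tangent space at any point consists of the quartics $G$ which vanish at all the nodes and are singular at $p$.

	We first claim that the locus in $\cU$ where $p$ and two other nodes $q, r$ lie on a line $\ell$ is nowhere dense.
	It is closed, so it suffices to find a tangent direction leaving it at each of its points.
	Let $c$ be a cubic vanishing at every node except $r$, and let $h$ be a linear form vanishing on $\ell$.
	Then $G = h c$ vanishes at all the nodes and is singular at $p$ and $q$.
	By \eqref{derivatives}, $\dot p = \dot q = 0$, while $\dot r$ fills a space of dimension $3$ as $h$ varies.
	So $\dot r$ is not always tangent to $\ell$.
	This proves the claim, and we remove this locus from $\cU$.

	Next, let $\ell$ be any line through $p$.
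	Let $\sigma \in H^0(\ell, \cO_\ell(4))$ be a section vanishing to order at least $2$ at each node on $\ell$.
	Pull $\sigma$ back by a linear projection onto $\ell$, to get a quartic $G_0$.
	Choose a linear form $h$ which vanishes on $\ell$ and at no node outside $\ell$.
	Choose a cubic $c$ which vanishes at the nodes on $\ell$, and such that $G_\sigma \eq G_0 + h c$ vanishes at the other nodes.
	Then $G_\sigma$ is singular at the nodes on $\ell$, is tangent to $\cU$, and restricts to $\sigma$.

	Suppose that $\ell$ joins $p$ to another node $q$ and lies on $X_F$.
	Take $\sigma \ne 0$ with double zeros at $p$ and $q$.
	In the direction $G_\sigma$ the line through the two nodes is stationary, and the restriction of $F$ to it has derivative $\sigma \ne 0$.
	Hence the closed locus where $X_F$ contains such a line is nowhere dense, and we remove it too.

	Now no line on $X_F$ through $p$ contains another node.
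	For such a line, $\sigma$ can be any section with a double zero at $p$.
	This says that $(F, z) \mapsto (F_2(z), F_3(z), F_4(z))$ is a submersion along its zero locus in $\cU \times \bP^3$.
	By Sard's theorem, the three surfaces $F_k = 0$ meet transversely for a dense set of $F \in \cU$.
	They then meet in $2 \cdot 3 \cdot 4 = 24$ points.
\end{proof}

\subsection{The branch sextic}
Let $\Sigma \subset \bP^3$ be the sextic $F_3^2 - F_2 F_4 = 0$, and let $Y$ be the double solid $w^2 = F_3^2 - F_2 F_4$.
Let $Z' \subset \bP^3$ be the projection from $p$ of the other nodes of $X_F$.

\begin{lemma}\label{sextic}
	Suppose that $F$ is transverse.
	\begin{anumerate}
	\item
		The surface $\Sigma$ is nodal, its $\delta + 23$ nodes are the points of $Z \sqcup Z'$, and $J(Y) \cong J(X_F)$.
	\item
		The set $Z \sqcup Z'$ is independent in degree $6$.
		For some $z_0 \in Z$, the complement of $z_0$ in it is independent in degree $5$.
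	\end{anumerate}
\end{lemma}
\begin{proof}
	The blow-up of $\bP^4$ at $p$ is a $\bP^1$-bundle over $\bP^3$.
	In fiber coordinates $(u : v)$, the blow-up $X'$ of $X_F$ at $p$ has equation $F_2 u^2 + 2 F_3 u v + F_4 v^2 = 0$.
	The equations
	\[
		F_2 u + (F_3 - w) v = 0, \qquad (F_3 + w) u + F_4 v = 0
	\]
	determine $w$ and define a morphism $X' \to Y$.
	It is an isomorphism over $\bP^3 \setminus Z$.
	At a point of $Z$ the $F_k$ give local coordinates on $\bP^3$.
	So $\Sigma$ and $Y$ have a node there, and the equations above describe a small resolution of that node.
	In particular $X'$ is smooth over $Z$, and the remaining singularities of $Y$ are the $\delta - 1$ nodes of $X'$.
	It follows that $\tY$ is the blow-up of $\tX_F$ along $24$ disjoint smooth rational curves.
	This does not change the intermediate Jacobian \cite{ClemensGriffiths}, and (a) is proved.

	The complete intersection $Z$ has Hilbert series
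	\[
		\frac{(1 - t^2) (1 - t^3) (1 - t^4)}{(1 - t)^4} = 1 + 4 t + 9 t^2 + 15 t^3 + 20 t^4 + 23 t^5 + 24 t^6 + \cdots.
	\]
	Thus $Z$ is independent in degree $6$, and some $23$ of its points are independent in degree $5$.
	To prove (b), it remains to show that quintics vanishing on $Z$ take arbitrary values on $Z'$.

	Let $q = (q_0, z)$ be a node of $X_F$ other than $p$.
	The vanishing of $F$ and $\partial F / \partial x_0$ at $q$ gives $F_3(z) = -q_0 F_2(z)$ and $F_4(z) = q_0^2 F_2(z)$.
	Since $z \notin Z$, we have $F_2(z) \ne 0$.
	Given a cubic $c = x_0^2 c_1 + x_0 c_2 + c_3$ through $p$, the quintic
	\[
		c_1 F_4 - c_2 F_3 + c_3 F_2
	\]
	vanishes on $Z$ and takes the value $F_2(z) \, c(q)$ at $z$.
	The values $c(q)$ can be prescribed arbitrarily, because the nodes of $X_F$ are independent in degree $3$.
\end{proof}

\begin{proposition}\label{closure}
	For $1 \le \delta \le 29$, the closure of $J(\cW_{\delta + 22})$ in $\cA_{30 - \delta}$ contains $J(\cV_\delta)$.
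\end{proposition}
\begin{proof}
	By Lemma~\ref{transverse}, it is enough to show that the closure contains $J(X_F)$ when $F$ is transverse.
	By Lemma~\ref{sextic}(b) and \S\ref{critical}, there is a disc of sextics through $\Sigma$, with coordinate $t = t_{z_0}$, along which all the nodes except $z_0$ persist.
	For small $t \ne 0$ these $\delta + 22$ nodes are independent in degree $5$, so the double solid belongs to $\cW_{\delta + 22}$.

	Blowing up the persistent nodes of the double solids gives a nodal degeneration with one node.
	By \eqref{betti}, its smooth fibers have
	\[
		b_3 = 2 (52 - \delta - 22) = 2 (30 - \delta).
	\]
	The resolution of its central fiber is $\tY$, which has the same third Betti number by Lemma~\ref{sextic}(a).
	By Lemma~\ref{onenode}, the intermediate Jacobians of the smooth fibers tend to $J(Y) \cong J(X_F)$.
\end{proof}

\section{Proof of the main theorem}\label{secProof}

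\begin{proof}[Proof of Theorem~\ref{thmmain}]
	We begin with (c).
	Apply Proposition~\ref{lowerbound} to the set $S$ of Proposition~\ref{subsets}.
	We get a component of $\cV_{30 - g}$, of dimension $g + 39$, whose image in $\cA_g$ has dimension at least $\min\left(g + 15, \frac{1}{2} g (g + 1)\right)$.
	Its closure contains $X_B$, which has finite stabilizer by Lemmas~\ref{stabilizers} and~\ref{independence}.
	By semicontinuity, its general $\PGL_5$-orbit has dimension $24$.
	The image therefore has dimension at most $g + 15$.
	Since $\dim \cA_g = \frac{1}{2} g (g + 1)$, this proves (c).

	Taking $g = 6$, we see that $J : \cV_{24} \to \cA_6$ is dominant.
	Every component of $\cV_{24}$ has dimension $45$, so the general fiber is nonempty of pure dimension $24$.
	By Lemma~\ref{stabilizers}, every orbit in $\cV_{24}$ has dimension $24$.
	The general fiber is thus a finite union of orbits, which is (a).

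	By Proposition~\ref{closure}, $J : \cW_{46} \to \cA_6$ is dominant as well.
	Every component of $\cW_{46}$ has dimension $37$, so the general fiber is nonempty of pure dimension $16$.
	By Lemma~\ref{stabilizers}, the orbits of $\PGL_4$ in it have dimension $15$.
	This gives (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cormain}]
	A smooth projective model of $\cA_6$ carries a nonzero bicanonical form \cite{DSS}.
	Hence no variety dominating $\cA_6$ is unirational.
	The birational quotient $\cV / \PGL_5$ is generically finite over $\cA_6$, so this form pulls back to a nonzero bicanonical form on a smooth projective model of it.
	This proves (a).

	A $\bQ$-factorial nodal sextic double solid is birationally superrigid \cite{CheltsovPark}.
	So two members of $\cW_{46}$ which are birational are isomorphic.
	Their branch surfaces are then projectively equivalent, because the double cover is the anticanonical map.
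	Now (b) follows from Theorem~\ref{thmmain}(b).

	In (c), $(J(X), \T)$ is a very general abelian sixfold.
	By \cite[Theorem~1.2]{EGFS2}, the class $n [\T]^5 / 5!$ is that of an algebraic cycle with integer coefficients only if $6$ divides $n$.
	If $X$ were stably rational, this class would be algebraic for $n = 1$ \cite[Theorem~4.1]{Voisin}.

	Finally, resolve a dominant map $\bP^3 \dashrightarrow X$ of degree $n$ to a morphism $\varphi : P \to \tX$, by blowing up points and smooth curves $D_i$.
	Then $J(P) = \prod_i J(D_i)$ as a ppav \cite{ClemensGriffiths}.
	The homomorphisms $\varphi_* : J(P) \to J(X)$ and $\varphi^* : J(X) \to J(P)$ are dual to each other and satisfy $\varphi_* \varphi^* = n$.
	Hence the sum of the push-forwards of the curves $D_i \subset J(D_i)$ of positive genus has class $n [\T]^5 / 5!$ in $J(X)$, and $6$ divides $n$.
\end{proof}

\section{Appendix}\label{secApp}

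\subsection{21 squares}
Here indices are taken modulo $3$.
Put $d_m \eq e_{m + 1} - e_m$ and $s \eq e_1 + e_2 + e_3$.
By \S\ref{choice} and the table \eqref{table}, the vectors $v(p)$ for $p \in N \setminus S_0$ are, up to nonzero scalars,
\begin{equation}\label{vectors}
	e_i, \qquad f_i - f_{i + 1} + d_m, \qquad f_i - e_i, \qquad f_i + s - e_i, \qquad f_i + 2 e_i - s,
\end{equation}
where $i, m \in \bZ / 3$.

\begin{lemma}\label{squares}
	The squares of the $21$ vectors \eqref{vectors} form a basis of $\Sym^2 \bC^6$.
\end{lemma}
\begin{proof}
	Suppose that a linear combination of the squares vanishes, and call its coefficients $\lambda_i$, $\mu_{i m}$, $\alpha_i$, $\beta_i$, $\gamma_i$, in the order of \eqref{vectors}.
	We separate the terms according to their degree in $f_1, f_2, f_3$.

	The six elements $(f_i - f_{i + 1})^2$ and $f_i^2$ are linearly independent.
	So the terms of degree $2$ give
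	\begin{equation}\label{degree2}
		\sum_m \mu_{i m} = 0, \qquad \alpha_i + \beta_i + \gamma_i = 0 \qquad \text{for all } i.
	\end{equation}

	Put $u_i \eq \sum_m \mu_{i m} d_m$.
	In degree $1$, we take the coefficient of $2 f_i$ and eliminate $\alpha_i$ by \eqref{degree2}.
	This gives
	\begin{equation}\label{degree1}
		u_i - u_{i - 1} + 3 \gamma_i e_i + (\beta_i - \gamma_i) s = 0.
	\end{equation}
	The coordinates of each $u_i$ have sum zero, so adding the coordinates in \eqref{degree1} shows that $\beta_i = 0$.
	Summing \eqref{degree1} over $i$ then gives $\sum_i \gamma_i (3 e_i - s) = 0$.
	Hence the $\gamma_i$ have a common value $\gamma$, and $\alpha_i = -\gamma$.

	Since $\sum_i (2 e_i - s)^2 = 4 \sum_i e_i^2 - s^2$, the terms of degree $0$ now read
	\begin{equation}\label{degree0}
		\sum_i (\lambda_i + 3 \gamma) e_i^2 + \sum_{i, m} \mu_{i m} d_m^2 - \gamma s^2 = 0.
	\end{equation}
	Adding the coefficients of $e_1 e_2$, $e_2 e_3$ and $e_3 e_1$, we get $-2 \sum_{i, m} \mu_{i m} - 6 \gamma = 0$.
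	By \eqref{degree2} this means that $\gamma = 0$, and so $\alpha_i = 0$.

	Equation \eqref{degree1} becomes $u_1 = u_2 = u_3$.
	The only linear relation between the $d_m$ is $d_1 + d_2 + d_3 = 0$.
	In view of \eqref{degree2}, it follows that $\mu_{i m} = \mu_m$ does not depend on $i$.
	Then \eqref{degree0} reduces to $\sum_i \lambda_i e_i^2 + 3 \sum_m \mu_m d_m^2 = 0$.
	These six squares are linearly independent, so all the coefficients vanish.
	As $\dim \Sym^2 \bC^6 = 21$, the lemma follows.
\end{proof}

\end{document}
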